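\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clai}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Cone}{\textnormal{Cone}}
\newcommand{\Sym}{\textnormal{Sym}}
\newcommand{\Alt}{\textnormal{Alt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}

\title{Homotopy types of asymptotic cones and Gottlieb spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
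\subjclass[2020]{Primary 20F69; Secondary 20F65, 55P15, 55Q52, 03H05}

\begin{document}

\begin{abstract}
We prove that a connected space with finitely many nontrivial homotopy groups, all of them finite, is weakly equivalent to an asymptotic cone of a finitely generated group if and only if its fundamental group equals its Gottlieb subgroup. The group can then be chosen elementary amenable. The condition is also necessary for finite complexes. It follows from an automatic continuity theorem, and requires no assumption on the local topology of the cone.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a word metric $d$, and let $\omega$ be a nonprincipal ultrafilter on $\N$. We consider the asymptotic cone
\[\Cone_\omega(G)=\lim_\omega\,(G,d/n).\]
Its homotopy type only depends on the quasi-isometry class of $G$ and on $\omega$. Questions about its possible fundamental groups go back to Gromov \cite{Gro}. Here we ask which homotopy types can occur.

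\subsection*{Cones with finite homotopy groups}

A connected CW complex $X$ is {\em Gottlieb} \cite{Go} if every element of $\pi_1(X)$ is the trajectory of the base-point under some homotopy from $\mathrm{id}_X$ to itself. Simply connected complexes and H-spaces are examples. It is {\em $\pi$-finite} if its homotopy groups are finite and almost all trivial. Our main result is the following classification.

\begin{thm}\label{main}
For a connected $\pi$-finite complex $X$, the following are equivalent:
\begin{enumerate}
\item\label{m1} $X$ is weakly equivalent to an asymptotic cone of a finitely generated group;
\item\label{m2} $X$ is weakly equivalent to an asymptotic cone of a finitely generated (locally finite)-by-$\Z$ group;
\item\label{m3} $X$ is Gottlieb.
\end{enumerate}
\end{thm}

In particular, the answer cannot be read from the homotopy groups, even together with the action of $\pi_1$. It involves the Postnikov invariants.

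\begin{cor}\label{parity}
For $k\ge 2$, let $X_k$ be the space with two nontrivial homotopy groups $\pi_1=\pi_k=\Z/2$ and nonzero Postnikov invariant. Then $X_k$ is weakly equivalent to an asymptotic cone of a finitely generated group if and only if $k$ is odd.
\end{cor}

Earlier realization results concern the fundamental group. Erschler and Osin \cite{EO} embedded any countable group into the fundamental group of a cone, and Dru\c tu and Sapir \cite{DS} realized its free product with itself continuum many times. Olshanskii, Osin and Sapir \cite{OOS} obtained the product of a circle and a tree as a cone, thus disproving Gromov's dichotomy. Cornulier and Tessera \cite{CT} then obtained the fundamental group $\Z/p$, from central quotients of Abels' group. In other directions, Riley \cite{Ri} characterized the groups all of whose cones are $k$-connected, and large fundamental groups are studied in \cite{Bu,CK,Ve}.

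\subsection*{An obstruction in every dimension}

The necessity part of Theorem \ref{main} is a case of the next result. We write $[K,M]_*$ for the set of based homotopy classes of maps, with its usual action of $\pi_1(M)$.

\begin{thm}\label{obs}
Let $M$ be an asymptotic cone of a finitely generated group, and $d\ge 1$. Suppose that $\pi_d(M)$ is countable, and that some finite complex of dimension $\le d$ admits a $d$-connected map to $M$. Then $\pi_1(M)$ acts trivially on $[K,M]_*$ for every connected complex $K$ of dimension $\le d$.
\end{thm}

\begin{cor}\label{cobs}
Let $M$ be an asymptotic cone of a finitely generated group. If $M$ is weakly equivalent to a complex $X$ which is either finite or $\pi$-finite, then $X$ is Gottlieb.
\end{cor}

By \cite{Go}, such an $X$ is a simple space, and in the finite case it is simply connected or has Euler characteristic zero. For instance, $\mathbf{RP}^{2k}$ and $S^1\vee S^2$ do not occur, although their fundamental groups do. For $d=1$, Theorem \ref{obs} says that $\pi_1(M)$ is abelian if it is finitely generated; compare \cite[Problem 7.12]{OOS}.

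\begin{rem}
We do not obtain a converse beyond the $\pi$-finite case. In particular, we do not know whether $S^2$ is weakly equivalent to an asymptotic cone of a finitely generated group.
\end{rem}

\subsection*{Beyond central extensions}

In \cite{CT,OOS}, topology is created by dividing by a central subgroup, whose cone is an abelian metric group. To reach arbitrary Postnikov invariants we divide by a nonabelian metric group, which is a model of the loop space $\Omega X$. This model is an ultralimit of finite groups with Hamming metrics. We embed these finite groups into lamplighter groups with weakly contractible ultralimit, and the quotients converge to its classifying space. This is a large-scale version of the step function construction of Hartman--Mycielski \cite{HM} and Segal \cite{Se}. The Gottlieb condition is what allows us to fit infinitely many of these finite quotients into one finitely generated group.

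\subsection*{Organization}

Section \ref{prel} collects the tools we use. Theorem \ref{obs} is proved in Section \ref{sobs}. The metric model of $\Omega X$ is built in Section \ref{smod} and the finite lamplighter groups in Section \ref{slamp}. They are assembled in Section \ref{send}, where Theorem \ref{main} and Corollary \ref{parity} are proved.

\section{Ultrapowers, metric groups}\label{prel}

\subsection{Ultrapowers}

We write ${}^*E$ for the ultrapower of a set $E$ along $\omega$, and $\nu\in{}^*\N$ for the class of the sequence $(n)$. Sets and maps are {\em internal} if they are ultraproducts of sets and maps. The cone of $G$ is the set of $g\in{}^*G$ of length at most $C\nu$ for some $C\in\N$, with the pseudo-distance $\lim_\omega d/n$, made Hausdorff. Like every ultralimit of metric spaces, it is complete. We use the following standard facts.

{\em Saturation.} Countably many internal conditions on countably many unknowns can be satisfied together if any finitely many of them can. Hence every sequence in an internal set extends to an internal sequence indexed by ${}^*\N$, and every countable partition of an internal set into nonempty internal sets is finite.

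{\em Overspill.} An internal subset of ${}^*\N$ containing $\N$ contains $\{1,\dots,J\}$ for some nonstandard $J$.

{\em Loeb measure.} For $J\in{}^*\N$, the normalized counting measure on the internal cube $\{0,1\}^J$ extends to a complete probability measure, for which each measurable set differs from an internal one by a null set \cite{Lo}. A set is {\em Souslin} if it has the form
\[\bigcup_{\sigma\in\N^\N}\ \bigcap_{k\ge 1}A_{\sigma(1),\dots,\sigma(k)}\]
with all $A_s$ internal. Since the measure is complete, Souslin subsets of the cube are measurable \cite[\S 29]{Ke}.

\subsection{Metric groups}

By a {\em metric group} we mean a group with a complete bi-invariant distance. A homogeneous metric space is $LC^\infty$ if for all $k\ge 0$ and $\eps>0$ there is $\delta>0$ such that every map from $S^k$ to a $\delta$-ball is null-homotopic in the concentric $\eps$-ball.

\begin{lem}\label{fib}
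Let $C$ be a metric group and $N$ a closed subgroup, both $LC^\infty$. Then $C\to C/N$ is a Serre fibration and $C/N$ is $LC^\infty$.
\end{lem}
\begin{proof}
We use Michael's finite-dimensional selection theorem, in its uniform form \cite{Mi}: given a uniformly equi-$LC^{k-1}$ family of complete subsets of a metric space and $\eps>0$, there is $\delta>0$ such that, for every lower semicontinuous map from a compact space of dimension $\le k$ to this family, every continuous $\delta$-approximate selection is $\eps$-close to a continuous selection.

The cosets of $N$ form such a family. Taking a constant approximate selection, we see that every map from a compact space of dimension $\le k$ to a $\delta$-ball of $C/N$ lifts to an $\eps$-ball of $C$. So $C/N$ is $LC^\infty$. Moreover the pull-back of $C\to C/N$ to a cube has local sections, so it is a principal $N$-bundle. This gives the homotopy lifting property for cubes.
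\end{proof}

\section{Proof of Theorem \ref{obs}}\label{sobs}

Write $M=\Cone_\omega(G)$, with base-point $o$, and let $F$ be the free group on the generators of $G$. Let $B(r)$ be the ball of radius $r\nu$ in ${}^*F$, and set $\FF=\bigcup_{r\in\N}B(r)$. The group $\FF$ acts transitively by isometries on $M$.

The prefixes of a reduced word $w\in\FF$ describe a Lipschitz path $p_w:[0,1]\to M$ from $o$ to $wo$. The path $p_{ww'}$ is obtained from $p_w\cdot wp_{w'}$ by erasing one backtrack, so these two paths are homotopic with fixed endpoints.

\subsection{Measurability of homotopy}

Let $E$ be an internal set. We call a family $(f_e)_{e\in E}$ of continuous maps $Y\to M$ {\em pointwise internal} if for each $y\in Y$ there is an internal map $e\mapsto x_e(y)\in{}^*G$ such that $x_e(y)$ represents $f_e(y)$.

\begin{lem}\label{sous}
Let $Z$ be a compact connected metric space, $Y$ a nonempty closed subset, and $(f_e)$ a pointwise internal family of maps $Y\to M$. The set of $e$ such that $f_e$ extends continuously to $Z$ is Souslin.
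\end{lem}
\begin{proof}
Choose a dense sequence $(z_i)$ in $Z$ containing a dense subset of $Y$. Let $A_{\sigma(1),\dots,\sigma(k)}$ be the internal set of those $e$ for which there exist $x_1,\dots,x_k\in{}^*G$ such that
\begin{itemize}
\item $x_i=x_e(z_i)$ whenever $z_i\in Y$;
\item $d(x_i,x_j)\le\nu/l$ whenever $l\le k$ and $d(z_i,z_j)\le 1/\sigma(l)$.
\end{itemize}
If $f_e$ extends, a modulus of continuity of the extension gives a $\sigma$ for which $e$ lies in all these sets. Conversely, given such a $\sigma$, saturation provides an infinite sequence $(x_i)$ satisfying all the conditions. Since $Z$ is connected, each $x_i$ represents a point of $M$. The map $z_i\mapsto x_i$ is uniformly continuous, so it extends to $Z$, and the extension agrees with $f_e$ on $Y$.
\end{proof}

We combine this with the following observation, akin to the self-correction argument of \cite{BLR}.

\begin{lem}\label{switch}
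Let $f$ be a measurable map from $\{0,1\}^J$ to a countable set. Suppose that for each $j\le J$, switching the $j$-th coordinate either always changes the value of $f$ or never does. Then the set of $j$ of the first kind is internal.
\end{lem}
\begin{proof}
There is an internal map $f'$ with finitely many values that agrees with $f$ outside a set of measure $<1/10$. The index $j$ is of the first kind if and only if switching it changes $f'$ on more than half of the cube. This condition is internal.
\end{proof}

Here is a first application, in the spirit of the theorem of Shelah \cite{Sh} on Peano continua, as proved by Pawlikowski \cite{Pa}. See also \cite{CK}.

\begin{lem}\label{loops}
If $\pi_1(M)$ is countable, each of its elements is represented by $p_w$ for some $w\in\FF$ with trivial image in ${}^*G$.
\end{lem}
\begin{proof}
It is enough to show that all sufficiently small loops are null-homotopic, since any loop can then be replaced by a fine inscribed polygon. Otherwise, by homogeneity, there are essential loops $\gamma_i$ at $o$ with diameter tending to $0$. Fix a nonstandard $J$. For $e\in\{0,1\}^J$, let $\gamma_e$ be the loop running through $\gamma_i^{e_i}$ on $[2^{-i},2^{1-i}]$, for every $i\in\N$. This family is pointwise internal. By Lemma \ref{sous}, applied to the square and its boundary, the map $e\mapsto[\gamma_e]\in\pi_1(M)$ is measurable. Switching a standard coordinate always changes it, and switching a nonstandard one never does. By Lemma \ref{switch}, $\N$ is internal, which contradicts overspill.
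\end{proof}

\subsection{Automatic continuity}

Results of a similar flavor, on the definability of analytic subgroups of small index, were obtained in \cite{KPR} by topological dynamics. The following proof is independent of them.

\begin{prop}\label{auto}
Let $\phi$ be a homomorphism from $\FF$ to a countable group, with kernel $H$. Suppose that $H\cap B(r)$ is Souslin for all $r$. Then $\phi(F)$ is finite, and $\phi$ is the restriction to $\FF$ of the ultrapower ${}^*F\to\phi(F)$ of $\phi|_F$.
\end{prop}

By translation, every fiber of $\phi$ meets every $B(r)$ in a Souslin set. We proceed in two steps.

\begin{clai}\label{c1}
If $(u_j)_{j\le J}$ is an internal sequence with $\sum|u_j|\le\nu$, then $\{j:u_j\in H\}$ is internal.
\end{clai}
\begin{proof}
The map $e\mapsto\phi(u_1^{e_1}\cdots u_J^{e_J})$ has Souslin fibers, so it is measurable. Switching $e_j$ multiplies its value by a conjugate of $\phi(u_j)^{\pm1}$. Apply Lemma \ref{switch}.
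\end{proof}

\begin{clai}\label{c2}
The set $H\cap B(r)$ is internal for some real $r>0$.
\end{clai}
\begin{proof}
List as $A_1,A_2,\dots$ the internal sets occurring in a Souslin description of $H\cap B(1)$. Whether an element of $B(1)$ lies in $H$ only depends on which of the $A_i$ contain it.

Suppose that the claim fails. Then for each $j\in\N$ there are $u_j\in H$ and $v_j\notin H$, both in $B(2^{-j})$, that are not separated by any of $A_1,\dots,A_j$. Extend $(u_j)$, $(v_j)$ and $(A_j)$ to internal sequences. By overspill, the length and non-separation conditions hold up to some nonstandard $J$. By Claim \ref{c1}, the set of $j\le J$ such that $u_j\in H$ and $v_j\notin H$ is internal. It contains $\N$, hence contains a nonstandard $j$. But for such a $j$, no $A_i$ with $i\in\N$ separates $u_j$ from $v_j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{auto}]
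By Claim \ref{c2}, the fibers of $\phi$ cut $B(r/2)$ into countably many internal sets, hence into finitely many. So $\phi$ is internal with finite image on $B(r/2)$, which contains $F$. Let $\psi$ be the ultrapower of $\phi|_F$. If the internal set $\{w\in B(r/2):\phi(w)\neq\psi(w)\}$ were nonempty, it would have a shortest element, and removing its last letter would give a contradiction. Finally, $B(r/2)$ generates $\FF$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{obs}]
Let $\alpha:K_0\to M$ be a based $d$-connected map, with $K_0$ finite of dimension $\le d$. The groups $\pi_1(M),\dots,\pi_d(M)$ are countable, hence so is $[K_0,M]_*$.

For a pointed complex $K$, let $\FF$ act on $[K,M]_*$ as follows: $w\cdot[\beta]=[\beta']$ if there is a free homotopy from $\beta'$ to $w\beta$ along which the base-point follows $p_w$. This action commutes with precomposition. If $\dim K\le d$, every based map $K\to M$ factors through $\alpha$ up to based homotopy. Therefore the stabilizer $H$ of $[\alpha]$ acts trivially on $[K,M]_*$. In particular $H$ is the kernel of the action on $[K_0,M]_*$. So it is normal, and it has countable index.

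An element $w$ lies in $H$ if and only if the map given by $\alpha$ on $K_0\times\{0\}$, by $w\alpha$ on $K_0\times\{1\}$ and by $p_w$ on $\{*\}\times[0,1]$ extends to $K_0\times[0,1]$. By Lemma \ref{sous}, Proposition \ref{auto} applies to $\phi:\FF\to\FF/H$.

An element of the kernel of $F\to G$ acts trivially on $M$ and defines a constant path, so it lies in $H$. Thus $\phi|_F$ factors through $G$, and by the proposition $H$ contains every $w\in\FF$ with trivial image in ${}^*G$. Such a $w$ acts on $[K,M]_*$ through the loop $p_w$. We conclude by Lemma \ref{loops}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cobs}]
The complex $X$ is Gottlieb exactly when $\pi_1(X)$ fixes $[\mathrm{id}_X]\in[X,X]_*$. If $X$ is finite, take $K=X$ in Theorem \ref{obs}. If $X$ is $\pi$-finite, we can suppose that it has finite skeleta. Let $K$ be its $d$-skeleton, where $\pi_k(X)=0$ for $k\ge d$. Theorem \ref{obs} applies, and the equivariant map $[X,X]_*\to[K,X]_*$ is injective.
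\end{proof}

\section{Metric models of loop spaces}\label{smod}

\subsection{Presheaves of finite groups}

Write $[d]=\{1,\dots,d\}$.

\begin{defn}
A {\em presheaf} is a contravariant functor $\cA$ from nonempty finite sets to finite groups. It has {\em degree $\le d$} if every $f\in\cA(V)$ such that $x^*f=1$ for all $x:[d]\to V$ is trivial. By convention, only the trivial presheaf has degree $0$.
\end{defn}

Restricting $\cA$ to ordered sets and monotone maps gives a simplicial group. Its realization $|\cA|$ is a topological group, and we call $\cA$ {\em connected} if $|\cA|$ is connected. Ellis \cite{El} showed that $\pi$-finite spaces can be modelled by finite simplicial groups. We need a relative version, and this is the only place where the Gottlieb condition enters the construction.

\begin{lem}\label{pair}
Let $X$ be connected, $\pi$-finite and Gottlieb. There exist a connected presheaf $\cY$ of finite degree and a normal subpresheaf $\cG$ such that $B|\cG|\simeq X$.
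\end{lem}
\begin{proof}
We refer to \cite{May} for simplicial methods. Choose $d\ge1$ with $\pi_k(X)=0$ for $k\ge d$, and represent $X$ by a minimal Kan complex. It has the following property:
\begin{itemize}
\item[$(*)$] there are finitely many simplices in each dimension, and each simplex is determined by its faces of dimension $<d$.
\end{itemize}
Property $(*)$ passes to subcomplexes, and from $Z$ to the function complex $Z^K$ whenever $K$ has finitely many simplices in each dimension.

By minimality, the component $\mathfrak{A}$ of the identity in $X^X$ is a simplicial group. Evaluation at the vertex is a Kan fibration $\mathfrak{A}\to X$, identifying $X$ with $\mathfrak{A}/\mathfrak{A}_*$, where $\mathfrak{A}_*$ is the stabilizer. As $X$ is Gottlieb, $\pi_1(\mathfrak{A})\to\pi_1(X)$ is onto, so $\mathfrak{A}_*$ is connected. Set
\[\mathfrak{Y}=\{\lambda\in\mathfrak{A}^{\Delta^1}:\lambda(0)\in\mathfrak{A}_*\},\qquad \mathfrak{G}=\{\lambda\in\mathfrak{Y}:\lambda(1)=1\}.\]
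Then $\mathfrak{Y}\simeq\mathfrak{A}_*$ is connected and $\mathfrak{Y}/\mathfrak{G}=\mathfrak{A}$. So $B\mathfrak{G}$ is the homotopy fiber of $B\mathfrak{A}_*\to B\mathfrak{A}$, which is $X$.

Let $EV$ be the simplicial set whose $k$-simplices are the elements of $V^{k+1}$. Put $\cY(V)=\textnormal{Hom}(EV,\mathfrak{Y})$ and $\cG(V)=\textnormal{Hom}(EV,\mathfrak{G})$. By $(*)$ these are presheaves of degree $\le d$. For a Kan complex $Z$, the natural map from the simplicial set $k\mapsto\textnormal{Hom}(E\{0,\dots,k\},Z)$ to $Z$ is a weak equivalence \cite[Prop.\ 1.20]{JT}. Hence the homomorphisms $\cY\to\mathfrak{Y}$ and $\cG\to\mathfrak{G}$ are weak equivalences.
\end{proof}

Write $V_+=V\sqcup\{*\}$, and extend maps by $*\mapsto *$. To a presheaf $\cA$ of degree $\le d$, with $d\ge1$, we attach the path and loop presheaves
\[P\cA(V)=\ker\big(\cA(V_+)\to\cA(\{*\})\big),\qquad\Omega\cA(V)=\ker\big(P\cA(V)\stackrel{r}{\to}\cA(V)\big),\]
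where both arrows are restrictions. Then $P\cA$ has degree $\le d$. Also $\Omega\cA$ has degree $\le d-1$, because a map $[d]\to V_+$ either avoids $*$ or takes fewer than $d$ values in $V$. On realizations, $|\Omega\cA|\to|P\cA|\to|\cA|$ is the usual path fibration over the identity component, with $|P\cA|$ contractible.

For $f\in\cA(V)$ and $v\in V$, let $f_v\in\cA(V_+)$ be the pull-back of $f$ by the retraction sending $*$ to $v$. If $f|_v=1$, then $f_v\in P\cA(V)$ and $r(f_v)=f$. The class of $f|_v$ in $\pi_0|\cA|=\cA([1])/rP\cA([1])$ does not depend on $v$. Call an element of $\cA(V)$ {\em constant} if it is pulled back from $\cA([1])$. Dividing $f$ by the constant $f|_v$, we see that the sequence
\begin{equation}\label{exact}P\cA(V)\stackrel{r}{\longrightarrow}\cA(V)\longrightarrow\pi_0|\cA|\longrightarrow 1\end{equation}
is exact.

\subsection{Ultralimits of Hamming metrics}

For $\cA$ of degree $\le d$ and $f\in\cA(V)$, let $\|f\|=\|f\|_d$ be the proportion of $x\in V^d$ such that $x^*f\neq 1$. This defines a bi-invariant distance. The choice of $d$ is immaterial, since
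\[\|f\|_d\le\|f\|_{d+1}\le(d+1)\|f\|_d.\]
Fix finite sets $V_k=\{1,\dots,|V_k|\}$ with $|V_k|\to\infty$, and a nonprincipal ultrafilter on the indices $k$. Let $\cA^\sharp$ be the ultralimit of the groups $\cA(V_k)$. It is a metric group.

For $\tau=(\tau_0,\dots,\tau_q)$ in the standard simplex, let $c_\tau:V_k\to\{0,\dots,q\}$ send $v$ to the least $i$ such that $v/|V_k|\le\tau_0+\dots+\tau_i$. The formula $(f,\tau)\mapsto(c_\tau^*f)_k$ is compatible with simplicial operators. It defines a continuous homomorphism
\[\varphi:|\cA|\to\cA^\sharp,\]
natural in $\cA$. (This uses the description of realizations by step functions, as in \cite{Dr}.)

\begin{prop}\label{sharp}
The group $\cA^\sharp$ is $LC^\infty$ and $\varphi$ is a weak equivalence. In particular, every path component of $\cA^\sharp$ contains a constant.
\end{prop}
\begin{proof}
We argue by induction on $d$, the case $d=0$ being trivial.

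For $s\in[0,1]$, let $e_s$ be the endomorphism of $P\cA(V)$ induced by collapsing to $*$ the first $\lfloor s|V|\rfloor$ points of $V$. For $x\in V^d$, the element $x^*e_sf$ of $P\cA([d])$ is a pull-back of $x^*f$. It equals $x^*e_{s'}f$ unless some coordinate of $x$ is collapsed by just one of $e_s,e_{s'}$. Therefore in $(P\cA)^\sharp$ we have $\|e_sf\|\le\|f\|$, and $s\mapsto e_sf$ is $d$-Lipschitz. As $e_0$ is the identity and $e_1$ is trivial, $(P\cA)^\sharp$ is contractible and $LC^\infty$.

Next we lift small elements, by the averaging argument which proves coboundary expansion of the simplex \cite{LM}. Let $f\in\cA(V)$ with $(d+1)\|f\|<1$. The proportion of $x\in V^d$ such that $f$ is nontrivial on $(x,v)$ has average $\|f\|_{d+1}$ over $v\in V$. So for some $v$ it is at most $(d+1)\|f\|<1$. For this $v$ we have $f|_v=1$, hence
\[f_v\in P\cA(V),\qquad r(f_v)=f,\qquad\|f_v\|\le(d+1)\|f\|.\]
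It follows that $r:(P\cA)^\sharp\to\cA^\sharp$ is an open map with kernel $(\Omega\cA)^\sharp$. It also follows that (\ref{exact}) passes to the ultralimit. So the image of $r$ is the path component of the identity, and $\varphi$ is bijective on $\pi_0$.

By the induction hypothesis and Lemma \ref{fib}, this open subgroup is $LC^\infty$, and $r$ is a Serre fibration onto it. Now $\varphi$ maps the path fibration of $|\cA|$ to this fibration. Both total spaces are contractible, and $\varphi$ is a weak equivalence on the fibers by induction. So it is one on the bases.
\end{proof}

\subsection{The action of the symmetric group}

From now on, $\cY$ is a connected presheaf of degree $\le d$, with $d\ge 1$, and $\cG$ is a normal subpresheaf. Write $P=P\cY$. By (\ref{exact}), $r:P(V)\to\cY(V)$ is onto. For $U\subset V$, collapsing $V\smallsetminus U$ to $*$ embeds $P(U)$ into $P(V)$; here $P(\emptyset)=1$.

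\begin{lem}\label{gen}
If $|V|\ge d$, the group $P(V)$ is generated by the $P(U)$ with $|U|=d$.
\end{lem}
\begin{proof}
Given $f\neq 1$, call $U$ bad if $f|_{U_+}\neq 1$. Take a bad set $U$ of least cardinality, so $|U|\le d$, and view $g=f|_{U_+}$ as an element of $P(V)$. The restriction of $g$ to $U'_+$ is a pull-back of $f|_{(U\cap U')_+}$. It is thus trivial if $|U'|\le|U|$ and $U'\neq U$. So $fg^{-1}$ has one bad set less than $f$ in cardinality $|U|$, and none of smaller cardinality. Iterate.
\end{proof}

Set $\Pi_V=\cY(V)\rtimes\Sym(V)$. Let $\Gamma_V$ be the intersection of $\cG(V)$ with the normal closure of $\Alt(V)$ in $\Pi_V$. It is a normal subgroup of $\Pi_V$.

\begin{lem}\label{period}
There is an infinite set $I\subset\N$ such that, for $|V|\in I$, the group $\Gamma_V$ has bounded index in $\cG(V)$ and contains its constants. Consequently, if $|V_k|\in I$ for all $k$, the ultralimit of the $\Gamma_{V_k}$ is all of $\cG^\sharp$.
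\end{lem}
\begin{proof}
Let $\bar P_V$ be the largest quotient of $P(V)$ on which $\Alt(V)$ acts trivially. The map $r$ sends the kernel of $P(V)\to\bar P_V$ into the normal closure of $\Alt(V)$. By Lemma \ref{gen}, $\bar P_V$ is a quotient of $P([d])$ when $|V|\ge d+2$. This bounds the index. It also shows that the maps $\bar P_{[j]}\to\bar P_{[j+1]}$ are eventually isomorphisms. Let $\bar P$ be their finite limit.

Fix $p\in P([1])$. For $U\subset V$, let $p_U\in P(V)$ be the pull-back of $p$ by the map sending $U$ to $1$ and the rest to $*$. The class $a_j\in\bar P$ of $p_U$ only depends on $j=|U|$, and $a_0=1$. We claim that $(a_j)$ is periodic.

Let $e_v$ be the endomorphism of $P(V)$ collapsing the single point $v$ to $*$, and put $\partial_vf=f\,e_v(f)^{-1}$. The $e_v$ are commuting idempotents. So for distinct $v_0,\dots,v_d$, the element $g=\partial_{v_0}\cdots\partial_{v_d}f$ is killed by each $e_{v_i}$. Since every $x\in V^d$ misses some $v_i$, we get $g=1$. Apply this to $f=p_U$, where $U$ contains the $v_i$ and $|U|=j+d+1$. We obtain a relation between $a_j,\dots,a_{j+d+1}$, of a form independent of $j$, in which each of $a_j$ and $a_{j+d+1}$ occurs exactly once. Thus $(a_{j+1},\dots,a_{j+d+1})$ is the image of $(a_j,\dots,a_{j+d})$ under a fixed permutation of $\bar P^{d+1}$. This proves the claim.

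Let $I$ consist of the large common multiples of the periods, over all $p$. For $|V|\in I$, each $p_V$ is trivial in $\bar P_V$. Every constant of $\cY(V)$ has the form $r(p_V)$, so the first assertion follows.

The ultralimit of the $\Gamma_{V_k}$ is a closed subgroup of finite index of $\cG^\sharp$. So it contains the identity component. It meets all components by Proposition \ref{sharp}.
\end{proof}

\section{Finite lamplighter groups}\label{slamp}

\subsection{Construction}

Let $m\ge 5$ with $m+d\in I$, and let $N\in\N\cup\{\infty\}$. Set $V=[d]\sqcup\Z/m$. Let $W$ be the set of injective maps $[d]\to V$, and $x_0\in W$ the inclusion. Define
\[D_N=\langle a,b\mid a^2,b^2,(ab)^N\rangle,\qquad\Lambda_N=D_N\wr\Z/m,\qquad T=\Pi_V\times\Lambda_N.\]
Put $\Phi=\cG([d])$. Let $\cL$ be the group of finitely supported maps from the set of {\em sites} $W\times\Lambda_N$ to $\Phi$. The group $T$ acts on $\cL$: the subgroup $\Sym(V)\times\Lambda_N$ permutes the sites by left multiplication, and $f\in\cY(V)$ conjugates the value at $(x,\lambda)$ by $x^*f$. Set
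\[\tilde Q_{m,N}=\cL\rtimes T.\]

For finite $N$, define $\iota:\Gamma_V\to\cL$ by $\iota(\gamma)(x,\lambda)=x^*\gamma$. This homomorphism is $T$-equivariant, and $\gamma$ and $\iota(\gamma)$ act in the same way on $\cL$ by conjugation. Hence the elements $\iota(\gamma)^{-1}\gamma$ form a normal subgroup of $\tilde Q_{m,N}$. We define
\[Q_{m,N}=\tilde Q_{m,N}\big/\{\iota(\gamma)^{-1}\gamma:\gamma\in\Gamma_V\}.\]

We mark all these groups by one finite alphabet $S$, independent of $m$ and $N$. It consists of
\begin{itemize}
\item a letter $t\in T$, which rotates $\Z/m\subset V$, fixes $[d]$, and whose $\Lambda_N$-component is the generator of $\Z/m$;
\item the elements of $\Sym([d]\sqcup\{0\})$, and those of $P([d])$, mapped to $\cY(V)$ through $P(V)$;
\item the letters $a,b\in\Lambda_N$, placed in coordinates $0$ and $\lfloor m/2\rfloor$ respectively;
\item the {\em lamp letters}, namely the elements of $\Phi$ placed at the site $(x_0,1)$.
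\end{itemize}
By Lemma \ref{gen}, the letters of the second kind and their conjugates by powers of $t$ generate $\Pi_V\times\{1\}$. So $S$ generates $\tilde Q_{m,N}$. The length of elements of $\Pi_V$ is bounded independently of $N$, so that
\begin{equation}\label{diam}\diam T\le 2|\Lambda_N|\end{equation}
as soon as $N$ is finite and large enough in terms of $m$.

\subsection{The scaling limit}

\begin{prop}\label{limit}
Let $m_k\to\infty$, let $N_k$ be finite and satisfy (\ref{diam}), and let $n_k=|W||\Lambda_{N_k}|$ be the number of sites. Every ultralimit of $Q_{m_k,N_k}$, with its word metric divided by $n_k$, is weakly equivalent to $B|\cG|$.
\end{prop}

We drop the index $k$ when possible. Since $|W|\to\infty$, we have $\diam T=o(n)$. In a word, a lamp letter following a prefix with image $g$ in $T$ modifies the site $g\cdot(x_0,1)$ and no other. Changing or deleting the lamp letters in a word for $\ell\in\cL$ produces any configuration supported in the support of $\ell$. So the word length $|\ell|$ is a nondecreasing function of the support. In particular it is invariant under conjugation in $\cL$, and the ultralimit $C$ of $(\cL,|\cdot|/n)$ is a metric group.

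\begin{clai}\label{contr}
The group $C$ is weakly contractible and $LC^\infty$.
\end{clai}
\begin{proof}
Let $K\subset C$ be compact and let $\ell^1,\ell^2,\dots$ be dense in $K$. Represent each $\ell^i$ by a sequence of geodesic words. Label each site in the support of $\ell^i$ by the position of a letter modifying it, divided by the length of the word, and label the other sites by $0$. Letting $i$ vary, we get for each $k$ a map $\theta$ from the sites to $[0,1]^\N$.

Fix a continuous surjection $c:[0,1]\to[0,1]^\N$ and a set-theoretic section $\kappa$. For $s\in[0,2]$, let $h_s$ be the restriction of configurations to the set of sites $\{\kappa\theta<s\}$. It defines a 1-Lipschitz endomorphism of $C$, with $h_0$ trivial and $h_2$ the identity.

For $s<s'$, the $i$-th labels of the sites where $h_s\ell^i$ and $h_{s'}\ell^i$ differ lie in an interval whose length $\eps$ tends to $0$ with $s'-s$, uniformly in $k$. Using the corresponding subword, we see that the distance between these two configurations is at most $\eps|\ell^i|+1+2\diam T$. So $s\mapsto h_s\ell^i$ is continuous in $C$. Hence $h$ is continuous on $K\times[0,2]$. It contracts $K$ to $1$ without increasing the distance to $1$.
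\end{proof}

\begin{clai}\label{emb}
The maps $\iota$ induce a bilipschitz embedding of $\cG^\sharp$ into $C$.
\end{clai}
\begin{proof}
Let $j$ be the number of $x\in W$ with $x^*\gamma\neq 1$. Counting sites gives $|\iota(\gamma)|\ge j|\Lambda_N|$. Conversely, for each such $x$, move in $T$ to an element taking $x_0$ to $x$. Then run around a spanning tree of the Cayley graph of $\Lambda_N$, using the letters $t,a,b$, which all fix $x_0$, and set the lamps on the way. Together with the final return to $1\in T$, this gives $|\iota(\gamma)|\le 7j|\Lambda_N|$. Since $j/|W|=\|\gamma\|+o(1)$, Lemma \ref{period} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
The image of $\cL$ in $Q_{m,N}$ is $o(n)$-dense, and the length of the image of $\ell$ is $\min_\gamma|\ell\,\iota(\gamma)|$, up to an error of $\diam T$. So the ultralimit is $C/\iota(\cG^\sharp)$. By the two claims, Proposition \ref{sharp} and Lemma \ref{fib},
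\[\cG^\sharp\to C\to C/\iota(\cG^\sharp)\]
is a Serre fibration with weakly contractible total space.

Let $|\cG|$ act on $C$ through $\iota\varphi$, and form the Borel construction $C'=(C\times E|\cG|)/|\cG|$. Its projection to $B|\cG|$ has fiber $C$, so it is a weak equivalence. The fibration $|\cG|\to C\times E|\cG|\to C'$ maps to the one displayed above, by weak equivalences on fibers and total spaces. Hence $C'\to C/\iota(\cG^\sharp)$ is a weak equivalence as well.
\end{proof}

\subsection{Relations}

Let $F$ now be the free group on $S$. All groups below are marked by $S$, and quotient maps respect the markings. Let $F_R$ be the subgroup of $F$ generated by the $t^jst^{-j}$ with $s\in S\smallsetminus\{t\}$ and $|j|\le R$. The union of the $F_R$ is the kernel of the map $F\to\Z$ given by the exponent sum of $t$.

We restrict $m$ to a subsequence along which $\tilde Q_{m,\infty}$ converges to a marked group $L$. Thus the relations of $L$ are the words that are trivial in $\tilde Q_{m,\infty}$ for all large $m$. As $\tilde Q_{m,\infty}$ maps onto $\Z/m$, the group $L$ maps onto $\Z$. Note also that a relation of $\tilde Q_{m,\infty}$ involves finitely many sites, and therefore holds in $Q_{m,N}$ for all large $N$.

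\begin{lem}\label{slab}
The image of each $F_R$ in $L$ is finite.
\end{lem}
\begin{proof}
We bound the order of its image in $\tilde Q_{m,\infty}$, for $m>4R+2$, independently of $m$. The projection to $\Pi_V$ lies in the image of $P(U)\rtimes\Sym(U)$, where $U=[d]\sqcup\{-R,\dots,R\}$. The projection to $\Lambda_\infty$ is generated by $4R+2$ involutions in distinct coordinates. So the projection to $T$ has bounded order. The lamps are supported on the orbits of $2R+1$ sites under this projection.
\end{proof}

The next lemma will prevent the topology of $Q_{m,N}$ from being unwrapped when we combine it with the groups built at smaller scales.

\begin{lem}\label{rel}
Let $E$ be a finite marked group. For every large enough $m$, there are words $u_1,u_2$, trivial in both $L$ and $E$, with the following property. If $N$ is a multiple of $2|E||\Phi|$, then every relation of $Q_{m,N}$ is a consequence of $u_1$, $u_2$ and the relations of $\tilde Q_{m,\infty}$.
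\end{lem}
\begin{proof}
Map the words in $t$ and the permutation letters onto $\Sym_{\textnormal{fin}}([d]\sqcup\Z)\rtimes\Z$. Those that are trivial in $E$ map onto a subgroup of finite index. This subgroup contains the finitary alternating group, because the latter is infinite and simple. So some word $y$, trivial in $E$, represents the 3-cycle $(0\;1\;2)$ of $\Z$. Let $y'$ represent the transposition $(2\;3)$ of $\Z$. Take $m$ large compared to the lengths of $y$ and $y'$. With $e=|E|$ and $h=\lfloor m/2\rfloor$, set
\[u_1=[y,t^my't^{-m}],\qquad u_2=[a,t^{-h}bt^h]^e.\]
Both words are trivial in $E$. They are trivial in $\tilde Q_{m',\infty}$ for $m'\gg m$, since the supports are then disjoint. So they are trivial in $L$.

Let $\Theta$ be the quotient of $\tilde Q_{m,\infty}$ by the normal closure of $u_1,u_2$. We have to show that $\Theta$ is a quotient of $Q_{m,N}$. In $\tilde Q_{m,\infty}$, the word $u_2$ represents $(ab)^{2e}$ in coordinate $0$. So the kernel of $\Lambda_\infty\to\Lambda_{2e}$ dies in $\Theta$. The lamp groups along an orbit of this kernel commute, and they become identified in $\Theta$. Hence $\Theta$ is a quotient of
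\[\Theta'=(\Phi^{\textnormal{ab}})^{W\times\Lambda_{2e}}\rtimes(\Pi_V\times\Lambda_{2e}).\]
Summing over the fibers of $\Lambda_N\to\Lambda_{2e}$ gives a quotient map $\tilde Q_{m,N}\to\Theta'$. It kills $\iota(\Gamma_V)$, as the cardinality of the fibers is divisible by $|\Phi|$. Finally, $u_1$ represents a nontrivial element of the simple group $\Alt(V)$, so $\Gamma_V$ dies in $\Theta$. Thus each $\iota(\gamma)^{-1}\gamma$ dies in $\Theta$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{send}

\subsection{Inserting one scale}

We approximate by HNN extensions of finite groups, as in the construction of amenable lacunary hyperbolic groups in \cite{OOS}.

\begin{prop}\label{step}
Let $G$ be a virtually free marked group mapping onto $L$, and let $\rho>0$. For every large enough $m$, there are a virtually free marked group $H$ and a constant $c$ such that, for infinitely many $N$, the image $G'$ of $F$ in $Q_{m,N}\times H$ has the following properties:
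\begin{enumerate}
\item\label{s1} $G'$ is a virtually free quotient of $G$ which maps onto $L$, and in which $F_m$ has finite image;
\item\label{s2} $G\to G'$ is injective on the ball of radius $\rho$;
\item\label{s3} $G'$ is $c$-dense in $Q_{m,N}\times H$, and for $(q,h)\in G'$,
\[\max(|q|,|h|)\le|(q,h)|_{G'}\le 2|q|+3|h|+c.\]
\end{enumerate}
\end{prop}
\begin{proof}
Choose a finite quotient $E$ of $G$ into which the ball of radius $\rho$ injects. Let $L'$ be the image of $G$ in $L\times E$. Fix a finite presentation of $G$. Let $m$ be so large that its relators hold in $\tilde Q_{m,\infty}$ and that Lemma \ref{rel} applies.

These relators and $u_1,u_2$ are trivial in $L$, so they belong to $F_R$ for some $R\ge m$. Let $H$ be the group presented by all relations of $L'$ that belong to $F_R$. It is an HNN extension, with stable letter $t$, of the image of $F_R$ in $L'$. This image is finite by Lemma \ref{slab}, so $H$ is virtually free. We have quotient maps $G\to H\to L'$. For large $N$, the group $Q_{m,N}$ is also a quotient of $G$. This gives (\ref{s1}) and (\ref{s2}).

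Let $B$ be the image in $H$ of $\bigcup_{|j|\le m}F_mt^j$. It is a finite set, independent of $N$. Read a word $w$ from the left, and insert $t^{\mp m}$ each time the current exponent sum of $t$ reaches $\pm m$. The resulting word $w'$ has length at most $2|w|$, and its image in $H$ lies in $B$. Since $t^m=1$ in $Q_{m,N}$, it has the same image there as $w$.

Given $(q,h)\in Q_{m,N}\times H$, let $u$ be a geodesic word for $h$, and $w$ a geodesic word for $u^{-1}q$ in $Q_{m,N}$. Then $uw'$ has length at most $2|q|+3|h|$ and represents $(q,h\beta)$ for some $\beta\in B$. This proves density. If moreover $(q,h)\in G'$, then $(1,\beta)\in G'$, and it remains to bound the length of $(1,\beta)$ in $G'$ independently of $N$.

Let $N$ be a multiple of $2|E||\Phi|$. Such a $\beta$ is the image in $H$ of a relation of $Q_{m,N}$. Since $u_1,u_2$ are trivial in $H$, Lemma \ref{rel} shows that it is also the image of a relation of $\tilde Q_{m,\infty}$. For each element $\beta\in B$ with this last property, fix such a relation $r_\beta$. When $N$ is large, these finitely many words are trivial in $Q_{m,N}$, and $r_\beta$ represents $(1,\beta)$. This proves (\ref{s3}).
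\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (\ref{m2}) implies (\ref{m1}), and (\ref{m1}) implies (\ref{m3}) by Corollary \ref{cobs}. Assume (\ref{m3}), and take $\cG$ and $\cY$ from Lemma \ref{pair}.

Start with $G_1=F$ and $\rho_1=1$. Given $G_k$ and $\rho_k$, apply Proposition \ref{step} with some $m_k\ge k$, obtaining $H_k$ and $c_k$. Then choose $N_k$ so large that (\ref{diam}) holds, and that the number of sites $n_k$ exceeds $n_{k-1}$, $kc_k$, and $k$ times the hyperbolicity constant of $H_k$. Let $G_{k+1}$ be the resulting group, and set $\rho_{k+1}=\rho_k+2kn_k$.

Let $G$ be the direct limit of the $G_k$. It maps onto $\Z$, and the kernel is locally finite since each $F_m$ has finite image. The balls of radius $kn_k$ in $G$ and in $G_{k+1}$ are isometric. Let $\omega$ be a nonprincipal ultrafilter containing $\{n_k:k\ge1\}$, and view it also as an ultrafilter on the indices $k$. By Proposition \ref{step}(\ref{s3}), $\Cone_\omega(G)$ is bilipschitz homeomorphic to
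\[\lim_\omega\,(Q_{m_k,N_k},d/n_k)\times\lim_\omega\,(H_k,d/n_k).\]
The second factor is a real tree, hence contractible. By Proposition \ref{limit}, the first is weakly equivalent to $B|\cG|\simeq X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{parity}]
Let $K=K(\Z/2,1)$, with mod 2 cohomology ring $\mathbf{F}_2[x]$. The space $X_k$ is the total space of the principal fibration over $K$ classified by $x^{k+1}$. It is Gottlieb if and only if some map $S^1\times X_k\to X_k$ restricts to the identity on $X_k$ and to the essential loop on $S^1$.

Such a map pulls $x$ back to $s+x$, where $s$ generates $H^1(S^1;\mathbf{F}_2)$. In $S^1\times X_k$ we then have
\[0=(s+x)^{k+1}=(k+1)\,sx^k.\]
Since $X_k\to K$ is $k$-connected, $x^k$ is nonzero on $X_k$. So $k$ is odd.

Conversely, if $k$ is odd, the multiplication $S^1\times K\to K$ pulls $x^{k+1}$ back to $1\times x^{k+1}$. It is therefore covered by a map $S^1\times X_k\to X_k$ whose restriction to $X_k$ is a homotopy equivalence. Composing with a homotopy inverse, we see that $X_k$ is Gottlieb. Now apply Theorem \ref{main}.
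\end{proof}

\end{document}
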